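\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\SL}{\mathrm{SL}(2;\C)}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wri}{\mathrm{wr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\begin{document}
\title[The colored Jones polynomial of a closed braid]{The Chern--Simons invariant and the Reidemeister torsion in the colored Jones polynomial of an arbitrary knot}
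\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $K$ be a knot of braid index at most $n$. We determine the asymptotic behavior of its $N$-dimensional colored Jones polynomial at $\exp(\xi/N)$, for complex $\xi$ near any regular point of the segment from $0$ to $2\pi\sqrt{-1}/n$. It is the inverse of the Alexander polynomial plus one term for each irreducible $\mathrm{SU}(2)$ representation, given by the Chern--Simons invariant and the twisted Reidemeister torsion of its complex deformation. The bound $2\pi/n$ is optimal. We also show that the two-sided form of the Gukov--Murakami conjecture fails for every hyperbolic knot.
\end{abstract}
\keywords{colored Jones polynomial, volume conjecture, Chern--Simons invariant, Reidemeister torsion, isomonodromic deformation}
\maketitle

\section{Introduction}
For a knot $K\subset S^3$, denote by $J_N(K;q)$ its $N$-dimensional colored Jones polynomial, with value $1$ on the unknot, and by $\Delta(K;t)$ its symmetric Alexander polynomial, with $\Delta(K;1)=1$.

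Chern--Simons theory predicts that for large $N$ the number $J_N(K;\exp(\xi/N))$ is a sum of contributions of representations of the knot group into $\SL$ \cite{Gukov,Witten}. Near $\xi=2\pi\I$ the prediction refines the volume conjecture. It is recorded in \cite{Murakami} in the following form.

\begin{conj}[\cite{GM,DG}]\label{conj}
Suppose that $K$ is hyperbolic. For every small $u\notin\pi\I\,\mathbb{Q}$, with $\xi=2\pi\I+u$,
\[
 J_N(K;\exp(\xi/N))\underset{N\to\infty}{\sim}
 \frac{\sqrt{-\pi}}{2\sinh(u/2)}T(u)^{1/2}\Bigl(\frac N\xi\Bigr)^{1/2}\exp\Bigl(\frac N\xi S(u)\Bigr).
\]
Here $S(u)$ and $T(u)$ are the Chern--Simons invariant and the twisted Reidemeister torsion of the deformed holonomy representation.
\end{conj}

H.~Murakami \cite{Murakami} proved this formula for the figure-eight knot and $0<u<\log((3+\sqrt5)/2)$, sharpening \cite{MY}. Other ranges of $\xi$ for the same knot are surveyed and extended in \cite{Murakami26}. For torus knots, Hikami and Murakami \cite{HM} found a formula consisting of $1/\Delta$ and a finite sum of terms of the same shape. These proofs begin with an explicit expression for $J_N$. For a general knot the following is known.

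\begin{thm}[\cite{GL}]\label{thm:GL}
For every knot $K$, the sequence $J_N(K;\exp(\xi/N))$ converges to $1/\Delta(K;e^\xi)$ for $\xi$ in some neighborhood of $0$.
\end{thm}

No irreducible representation contributes in that neighborhood. Our aim is to go beyond it and to obtain the formula of Hikami and Murakami for all knots.

Let $E_K$ be the exterior of $K$ and $m$ its meridian. Let $\mathcal R(\theta)$ be the set of conjugacy classes of irreducible representations $\rho\colon\pi_1(E_K)\to\SU$ with $\Tr\rho(m)=2\cos(\theta/2)$. We call $\theta$ \emph{regular} if $\Delta(K;e^{\I\theta})\ne0$ and the restriction
\[
 H^1(E_K;\operatorname{Ad}\rho)\to H^1(m;\operatorname{Ad}\rho)
\]
is injective for each $\rho\in\mathcal R(\theta)$. This is the usual condition under which the torsion with respect to $m$ is defined \cite{Porti}. For regular $\theta$ the set $\mathcal R(\theta)$ is finite. Each of its elements extends to a holomorphic family $\rho_\xi$ of $\SL$ representations, for $\xi$ near $\I\theta$, such that $\rho_\xi(m)$ has eigenvalues $e^{\pm\xi/2}$.

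\begin{thm}\label{thm:main}
Let $K$ be a knot that is the closure of a braid with $n$ strands, and let $\theta$ be regular with $0<\theta<2\pi/n$. Then, uniformly for $\xi$ in a neighborhood of $\I\theta$ in $\C$,
\begin{multline}\label{eq:main}
 J_N(K;\exp(\xi/N))=\frac{1+O(N^{-1})}{\Delta(K;e^\xi)}\\
 +\frac{\sqrt{-\pi}}{2\sinh(\xi/2)}\Bigl(\frac N\xi\Bigr)^{1/2}
 \sum_{\rho\in\mathcal R(\theta)}T_\rho(\xi)^{1/2}\exp\Bigl(\frac N\xi S_\rho(\xi)\Bigr)\bigl(1+O(N^{-1})\bigr).
\end{multline}
The functions $S_\rho$ and $T_\rho^{1/2}$ are holomorphic and independent of $N$, and have the following meaning.
\begin{enumerate}
\item Up to sign, $T_\rho(\xi)$ is the cohomological twisted Reidemeister torsion of $\rho_\xi$ with respect to $m$.
\item Put $\eta:=2\,dS_\rho/d\xi$. On the eigenline where $\rho_\xi(m)$ acts by $e^{\xi/2}$, the longitude acts by $e^{\eta/2}$, and
\[
 S_\rho(\xi)\equiv\CS_{\xi,\eta}(\rho_\xi)+\frac{\xi\eta}4\pmod{4\pi^2\Z}.
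\]
\end{enumerate}
\end{thm}

The two invariants are recalled in Section~\ref{sec:top}. The range of $\theta$ does not depend on the length of the braid. The sum is non-empty whenever the Levine--Tristram signature at $e^{\I\theta}$ is non-zero \cite{Herald,HK}.

The terms of the sum oscillate on the imaginary axis and in general grow exponentially on one side of it. Thus we obtain an equivalence of the same form as Conjecture~\ref{conj} for a large class of hyperbolic knots.

\begin{cor}\label{cor}
Let $\beta$ be a braid with $n\ge2$ strands whose closure is a knot, and let $K_k$ be the closure of $\beta$ followed by $k$ positive full twists. Fix $\tau$ with $2\pi<n^2\tau<4\pi$. If $k$ is large, then $\mathcal R(\tau/k)$ has exactly one element $\rho$, and for $\xi$ near $\I\tau/k$ with $\Re\xi<0$,
\[
 J_N(K_k;\exp(\xi/N))\underset{N\to\infty}{\sim}
 \frac{\sqrt{-\pi}}{2\sinh(\xi/2)}T_\rho(\xi)^{1/2}\Bigl(\frac N\xi\Bigr)^{1/2}\exp\Bigl(\frac N\xi S_\rho(\xi)\Bigr).
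\]
The right-hand side grows exponentially.
\end{cor}

If $\beta$ is pseudo-Anosov, then $K_k$ is hyperbolic for large $k$, and its volume tends to that of the mapping torus of $\beta$ \cite{Thurston}. So the corollary covers hyperbolic knots of arbitrarily large volume.

\begin{rem}
The bound $2\pi/n$ cannot be increased. For the $(n,b)$ torus knot and $\theta$ slightly larger than $2\pi(1/n+1/b)$, the expansion in \cite{HM} contains two terms, indexed by $b\pm n$, from a component of the character variety whose arc of $\SU$ characters has already ended.
\end{rem}

\begin{rem}
The $(-2,3,7)$ pretzel knot is a closed $3$-braid, and its irreducible characters form a single curve \cite{Mattman}. For this knot the functions in \eqref{eq:main} therefore come from the same curve of characters as those in Conjecture~\ref{conj}.
\end{rem}

The closest earlier results concern the special values $q=\exp(2\pi\I/k)$, $k\in\Z$. There \eqref{eq:main} is a case of Witten's asymptotic conjecture. Its version for knots was formulated by Charles and March\'e, who proved it for the figure-eight knot and for torus knots \cite{CM}. For mapping tori, see Jeffrey \cite{Jeffrey}, Charles \cite{Charles}, and Andersen and Petersen \cite{AP}. Like them, we reduce a trace to the fixed points of a symplectic map. To leave the unit circle, however, we need errors that are exponentially small. We get them by constructing a cycle of integration on which the \emph{modulus} of the integrand is largest exactly at the $\SU$ representations.

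Theorem~\ref{thm:main} does not reach $\xi=2\pi\I$, and we do not prove the volume conjecture or Conjecture~\ref{conj}. About the latter we show that it must be restricted to one side of the imaginary axis.

\begin{thm}\label{thm:side}
Let $K$ be any knot and $0<\theta\le2\pi$. Let $F$ be holomorphic near $\I\theta$, with $\Re F(\I\theta)>0$. Then the equality
\[
 \limsup_{N\to\infty}\frac1N\log\bigl|J_N(K;\exp(\xi/N))\bigr|=\Re F(\xi)
\]
cannot hold almost everywhere in a neighborhood of $\I\theta$. In particular Conjecture~\ref{conj}, with $S$ holomorphic at $0$ and $\Im S(0)$ equal to the volume, fails for every hyperbolic knot.
\end{thm}

The same restriction is needed in the limit formula of \cite{MY}. The conjecture for $\Re u>0$, which is the side treated in \cite{Murakami}, is not affected.

Section~\ref{sec:int} expresses $J_N$ as an integral of a holomorphic form. Section~\ref{sec:app} chooses the cycle and applies the saddle point method. Section~\ref{sec:top} identifies $S_\rho$ and $T_\rho$. Two propositions used on the way are proved in Sections~\ref{sec:short} and \ref{sec:unitary}. The last two sections prove Corollary~\ref{cor} and Theorem~\ref{thm:side}.

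\section{An integral formula for closed braids}\label{sec:int}
We may assume $n\ge2$. Represent the braid by a smooth path of distinct points $z_1(t),\dots,z_n(t)\in\C$, $0\le t\le1$, constant near both ends. Thus $z_i(1)=z_{\sigma(i)}(0)$ for an $n$-cycle $\sigma$. Put
\[
 a:=\frac{\xi}{2\pi\I},\qquad c_{ij}:=\frac{d}{dt}\log(z_i-z_j),\qquad q:=e^{\xi/N}.
\]
The writhe $\wri$ satisfies $\sum_{i<j}\int_0^1c_{ij}\,dt=\pi\I\,\wri$.

Let $e,f,h$ be the standard basis of $\g:=\mathfrak{sl}(2;\C)$, and put $\Omega:=e\otimes f+f\otimes e+\frac12h\otimes h$. On $(\operatorname{Sym}^{N-1}\C^2)^{\otimes n}$ consider the Knizhnik--Zamolodchikov equation
\begin{equation}\label{eq:KZ}
 \frac{\partial}{\partial t'}U(t',t)=\frac aN\sum_{i<j}c_{ij}(t')\,\Omega_{ij}\,U(t',t),\qquad U(t,t)=1.
\end{equation}
By the Drinfeld--Kohno theorem \cite[Chapter XIX]{Kassel}, its monodromy is equivalent, on each multiplicity space, to the braid group representation given by the $R$-matrix. Hence
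\begin{equation}\label{eq:trace}
 J_N(K;q)=\frac{q^{-\wri(N^2-1)/4}}{[N]}Z_N,\qquad Z_N:=\Tr\bigl(\sigma\,U(1,0)\,q^{h/2}\bigr),
\end{equation}
where $[N]=\sinh(\xi/2)/\sinh(\xi/2N)$ and $\sigma$ permutes the factors. The identity holds as power series in $\xi$, and so by analyticity for all $\xi$. It fixes our convention for mirror images.

Since $\sigma U(1,0)$ commutes with $\SL$, we may replace $q^{h/2}$ by the average $\mathsf Q$ of its $\SU$ conjugates. This average commutes with $\SL$.

Let $\mathcal O\subset\g$ be the set of matrices $vw-\frac12$, where $v$ is a column vector, $w$ is a row vector, and $wv=1$. Put $X:=\mathcal O^n$ and $W:=(\C P^1)^n$. For $A=(A_1,\dots,A_n)\in X$ put
\[
 \mu:=\sum_iA_i,\qquad \Gamma_i:=a\sum_{j\ne i}c_{ij}A_j,\qquad H:=a\sum_{i<j}c_{ij}\Tr(A_iA_j),
\]
and denote the eigenvalues of $\mu$ by $\pm s$. The classical limit of \eqref{eq:KZ} is the Schlesinger system, as Reshetikhin observed \cite{Reshetikhin}:
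\begin{equation}\label{eq:Sch}
 \dot v_i=\Gamma_iv_i,\qquad \dot w_i=-w_i\Gamma_i,\qquad\text{so that}\quad \dot A_i=[\Gamma_i,A_i].
\end{equation}
It conserves $\mu$.

Write $|v\rangle:=\bigotimes_iv_i^{\otimes(N-1)}$ and $\langle w|:=\bigotimes_iw_i^{\otimes(N-1)}$. If all $w_iv_i\ne0$, the pair $(w,v)$ determines a point of $X$ after rescaling. Put $\Psi_0(w,v):=\sum_i\log(w_iv_i)$. By \emph{affine coordinates} we mean $v_i=(1,x_i)^{\mathsf T}$ and $w_i=(1,y_i)$.

\begin{prop}\label{prop:short}
Let $B\subset X$ be compact and $|\xi|\le2\pi$. If $t'-t\ge0$ is small enough, independently of $N$, then the following hold uniformly.
\begin{enumerate}
\item If $(w,v)$ determines a point in a fixed neighborhood of $B$, then
\[
 \langle w|U(t',t)|v\rangle=e^{N\Psi(w,v)}\chi(w,v)\bigl(1+O(N^{-1})\bigr).
\]
Here $\Psi-\Psi_0$ is a holomorphic function of that point and of $\xi$, of size $O(t'-t)$. The function $\chi$ is holomorphic and nowhere zero, and $\chi^2=\det(\partial^2\Psi/\partial x_i\partial y_j)$ in affine coordinates.
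\item For a solution of \eqref{eq:Sch} with $A(t)\in B$, at $(w(t'),v(t))$ we have
\[
 \Psi=-\int_t^{t'}H,\qquad \xi\frac{\partial\Psi}{\partial\xi}=\int_t^{t'}H,\qquad
 d\Psi=\sum_i\bigl(dw_i\,v_i(t')+w_i(t)\,dv_i\bigr).
\]
\item For each $\varepsilon>0$ there is $C_\varepsilon$ such that for all $w$ and $v$
\[
 |\langle w|U(t',t)|v\rangle|\le e^{C_\varepsilon(t'-t)N}\prod_i\bigl(|w_iv_i|+\varepsilon|w_i||v_i|\bigr)^{N-1}.
\]
\end{enumerate}
\end{prop}

The proof is postponed to Section~\ref{sec:short}.

The projection $X\to W$, $A\mapsto([w_i])$, has affine spaces as fibers. So its smooth sections are all homotopic. We orient them by $W$. Consider the invariant holomorphic volume form
\[
 \nu_N:=\prod_i\frac{N}{2\pi\I}\frac{dx_i\wedge dy_i}{(1+x_iy_i)^2}.
\]
With the normalization $w_iv_i=1$, Schur's lemma gives $\int|v\rangle\langle w|\,\nu_N=1$ over the section $x=\bar y$.

Choose a subdivision $0=t_0<\dots<t_L=1$ with $L\ge2$. Put $U_1:=U(t_1,t_0)\mathsf Q$, and $U_j:=U(t_j,t_{j-1})$ for $j>1$. Inserting the identity $L$ times, we get
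\begin{equation}\label{eq:int}
 Z_N=\int_{\mathcal C}\prod_{j=1}^L\langle w^j|U_j|v^{j-1}\rangle\,\nu_N(A^j),\qquad A^L_i=A^0_{\sigma(i)}.
\end{equation}
The integrand is an $\SL$-invariant holomorphic form of top degree on $X^L$. By Stokes' theorem, $\mathcal C$ may be \emph{any} smooth section of $X^L\to W^L$.

A conjugate of $q^{h/2}$ moves $v$ by $O(N^{-1})$. Thus $\mathsf Q$ changes the estimates of Proposition~\ref{prop:short} only by a bounded factor. On a solution of \eqref{eq:Sch}, part (2) shows that this factor is
\begin{equation}\label{eq:Q}
 \int_{\SU}\exp\Bigl(\frac\xi2\Tr(ghg^{-1}\mu)\Bigr)dg+O(N^{-1})=\frac{\sinh(\xi s)}{\xi s}+O(N^{-1}).
\end{equation}

\section{Estimating the integral}\label{sec:app}
\subsection{Monodromy}
Let $0<\Re a<1/2$ and let $R$ be large. Put $X_\xi:=\{A\in X\mid|\Re(as)|<1/2\}$. For $A\in X_\xi$ the Fuchsian equation
\begin{equation}\label{eq:Fuchs}
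 \frac{dY}{d\zeta}=\mathcal B(\zeta)Y,\qquad \mathcal B(\zeta):=\sum_i\frac{aA_i}{\zeta_i},\qquad \zeta_i:=\zeta-z_i(t),
\end{equation}
has a unique solution of the form $Y=(1+O(\zeta^{-1}))(\zeta/R)^{a\mu}$ at infinity. Take standard loops around the $z_i(t)$, based at $R$ and varying continuously with $t$. Continuation along the $i$th loop changes $Y$ to $YM_i$, where $M_i$ lies in the conjugacy class $C_\xi:=\exp(\xi\mathcal O)$. This defines an equivariant holomorphic map $\M_t\colon X_\xi\to C_\xi^n$. The ordered product of the $M_i$ is $e^{\xi\mu}$.

The map $\M_t$ is injective, and hence an open embedding. Indeed, the $M_i$ determine $\mu$. Near $z_i$ we have $Y=g(\zeta)\zeta_i^{aA_i'}$, where $g$ is holomorphic and invertible and $A_i'\in\mathcal O$ is determined by $M_i=e^{\xi A_i'}$. So if $Y$ and $\tilde Y$ have the same monodromy, then $\tilde YY^{-1}=1$ by Liouville's theorem.

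By Schlesinger's theorem (see \cite{JMU}), a path $A(t)$ in $X_\xi$ solves \eqref{eq:Sch} if and only if $\M_t(A(t))$ is constant. Let $\kappa$ be the flow from $t=0$ to $t=1$ followed by $\sigma$. Then $\M_0$ conjugates $\kappa$ to the Artin action of the braid on $C_\xi^n$. Closed solutions of \eqref{eq:Sch} therefore correspond to representations of $\pi_1(E_K)$; compare \cite{Lin}.

Put $\alpha:=\sum_idw_i\,v_i$, where $w_iv_i=1$. Then $d\alpha$ is a holomorphic symplectic form on $X$. If we also require $|w_i|=1$, then $\Re\alpha$ is a well-defined $1$-form on $X$.

\begin{prop}\label{prop:unitary}
Let $\xi=\I\theta$ with $0<\theta<2\pi/n$. Then the image of $\M_t$ contains $(C_\xi\cap\SU)^n$. If $R$ is large enough, the preimage $\Lambda_t$ of this set is a smooth section of $X\to W$ that depends smoothly on $t$, and $\Re\alpha|_{\Lambda_t}=dG_t$ for a function $G_t$ on $W$.
\end{prop}

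This is proved in Section~\ref{sec:unitary}. We normalize $G_t$ to have mean zero. Then $\sigma$ identifies $(\Lambda_1,G_1)$ with $(\Lambda_0,G_0)$.

\subsection{The cycle}
In this subsection $\xi=\I\theta$. The flow maps $\Lambda_{t_{j-1}}$ to $\Lambda_{t_j}$, and so induces a diffeomorphism $\phi_j$ of $W$. For $u,w\in W$ take unit representatives, and take unit vectors $e_i$ with $w_ie_i=0$. Put $d_i:=|u_ie_i|$ and $d(u,w)^2:=\sum_id_i^2$. The next lemma is a global version of the good contours of Sj\"ostrand \cite{Sjostrand}.

\begin{lem}\label{lem:cycle}
If the subdivision is fine enough, there are an $\SU$-invariant section $\mathcal C$ and constants $c,C>0$ such that on $\mathcal C$
\[
 \prod_j|\langle w^j|U_j|v^{j-1}\rangle|\le C\exp\Bigl(-cN\sum_jd\bigl(\phi_j^{-1}(w^j),w^{j-1}\bigr)^2\Bigr).
\]
\end{lem}
\begin{proof}
Let $(w,\hat v)$ be the point of $\Lambda_t$ over $w$. For $\lambda>0$ define
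\[
 v_i(u,w):=\hat v_i-\frac{\lambda\,(u_i\hat v_i)\,\overline{u_ie_i}}{1+\lambda d_i^2}\,e_i.
\]
Then $w_iv_i=1$ and $u_iv_i=u_i\hat v_i/(1+\lambda d_i^2)$.

The function $\sum_i\log|u_i\hat v_i|+G_t(w)-G_t(u)$ is bounded above. It vanishes to second order at $u=w$, because $dG_t=\Re\alpha$. Hence it is at most a constant times $d(u,w)^2$. Also $\log(1+\lambda d_i^2)\ge d_i^2\log(1+\lambda)$. So we can fix $\lambda$, independent of $t$, with
\[
 F_0(u,w):=\sum_i\log|u_iv_i(u,w)|+G_t(w)-G_t(u)\le-d(u,w)^2.
\]
Define $\mathcal C$ by $v^{j-1}=v(\phi_j^{-1}(w^j),w^{j-1})$, using $t=t_{j-1}$.

Fix $r>0$ such that no $u_iv_i$ vanishes when $d(u,w)\le r$. On that set, Proposition~\ref{prop:short}(1) applies once the subdivision is fine. Put
\[
 F_j(u,w):=\Re\Psi_j\bigl(\phi_j(u),v(u,w)\bigr)+G_{t_{j-1}}(w)-G_{t_j}(\phi_j(u)),
\]
where $\Psi_j$ is the phase of the $j$th step. As the mesh tends to zero, $F_j-F_0$ tends to zero in $C^2$. By Proposition~\ref{prop:short}(2) and the relation $w_i\,dv_i=-dw_i\,v_i$, the differential of $F_j$ vanishes along $u=w$. So $F_j$ equals a small constant $\gamma_j$ there, and Taylor's theorem gives
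\[
 F_j\le\gamma_j-d(u,w)^2/2.
\]
For $d(u,w)\ge r$ we use Proposition~\ref{prop:short}(3), choosing first $\varepsilon$ and then the mesh small. Since $e^{F_0}\le e^{-r^2}$, it gives the corresponding bound with $\gamma_j-r^2/2$.

The functions $G_{t_j}$ cancel in the product over $j$. It remains to see that $\sum\gamma_j=0$. Evaluate on the constant solution $A_i=h/2$, which lies in $\Lambda_t$. For it $|v\rangle$ is the highest weight vector, on which $\sigma U(1,0)$ acts by $q^{\wri(N-1)^2/4}$. This has modulus one.
\end{proof}

The sum in the lemma vanishes exactly on the closed solutions of \eqref{eq:Sch} in $\Lambda_t$, that is, on the $\SU$ representations.

\begin{lem}\label{lem:clean}
The number $\theta\in(0,2\pi/n)$ is regular if and only if, at each fixed point of $\kappa$ in $\Lambda_0$, the kernel of $1-d\kappa$ is the tangent space of the conjugation orbit.
\end{lem}
\begin{proof}
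The kernel is the space of cocycles whose restriction to $m$ is a coboundary. This settles the irreducible case. At an abelian fixed point, $d\kappa$ is the direct sum of the Burau matrices at $e^\xi$ and $e^{-\xi}$. Up to a unit, the determinant of one minus the reduced Burau matrix at $e^\xi$ is $\Delta(K;e^\xi)(1-e^{n\xi})/(1-e^\xi)$ \cite{Birman}. As $e^{n\xi}\ne1$, the Burau matrix is the direct sum of the reduced one and $1$, and the claim follows.
\end{proof}

\subsection{The saddle points}
Let $\theta$ be regular. We keep the cycle $\mathcal C$ and let $\xi$ vary near $\I\theta$. The estimates above depend continuously on $\xi$. So, up to an exponentially small error, \eqref{eq:int} is the sum of integrals over small tubes around finitely many $\SU$-orbits. One orbit is abelian, and there is one free $\mathrm{SO}(3)$-orbit for each $\rho\in\mathcal R(\theta)$.

In such a tube, and in affine coordinates, the integrand is
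\begin{equation}\label{eq:local}
 \Bigl(\frac N{2\pi\I}\Bigr)^{nL}e^{N\Phi}\prod_j\chi_j\prod_{i,j}\frac{dx_i^j\wedge dy_i^j}{1+x_i^jy_i^j},
\end{equation}
multiplied by $1+O(N^{-1})$ and by the factor coming from $\mathsf Q$. Here
\[
 \Phi:=\sum_j\bigl(\Psi_j(w^j,v^{j-1})-\Psi_0(w^j,v^j)\bigr).
\]
We have $d\Phi=\sum_j\Theta_j$, where
\[
 \Theta_j:=d\Psi_j-\sum_i\frac{dw_i^j\,v_i^j}{w_i^jv_i^j}-\sum_i\frac{w_i^{j-1}dv_i^{j-1}}{w_i^{j-1}v_i^{j-1}}
\]
collects the components along $dy^j$ and $dx^{j-1}$. By Proposition~\ref{prop:short}(2), the equation $\Theta_j=0$ says locally that the flow carries $A^{j-1}$ to $A^j$. Thus the critical points are the closed solutions.

On a real slice transverse to the orbit, $\Re\Phi$ has a non-degenerate maximum when $\xi=\I\theta$, by Lemmas~\ref{lem:cycle} and \ref{lem:clean}. Since the form is invariant, we may first integrate over the orbit and then project the slice to a complex transversal. On that transversal the Hessian of $\Phi$ has negative definite real part on a real subspace of half the real dimension. It is therefore non-degenerate. The ordinary saddle point method now applies, uniformly for $\xi$ near $\I\theta$, with relative error $O(N^{-1})$.

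For $\rho\in\mathcal R(\theta)$ the saddle point has monodromy $\rho_\xi$. Denote the critical value by $\Phi_\rho(\xi)$, and put
\begin{equation}\label{eq:S}
 S_\rho(\xi):=\xi\Phi_\rho(\xi)-\wri\,\xi^2/4.
\end{equation}

Consider an exact sequence
\[
 0\to\g\xrightarrow{\iota}V\xrightarrow{P}V'\xrightarrow{\varpi}\g\to0
\]
with given volume forms on $V$ and $V'$. We write $\det'(P;\varpi)$ for the determinant of the induced map $V/\iota\g\to\ker\varpi$. On $\g$ we use the volume form of a basis of $\mathfrak{su}(2)$ that is orthonormal for $-\Tr$. Below, $\iota$ is always the infinitesimal action. When $V=V'$ we use the same volume form twice, and its choice does not matter. By Lemma~\ref{lem:clean} the number
\[
 \delta:=\det{}'(1-d\kappa;d\mu)
\]
is defined and non-zero. The following calculation is modeled on the clean trace formula of \cite{DuG}.

\begin{lem}\label{lem:irr}
Up to a fourth root of unity independent of $N$, the contribution of $\rho$ to $Z_N$ is
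\[
 \sqrt\pi\,N^{3/2}\,\frac{\sinh(\xi s)}{\xi s}\,\delta^{-1/2}e^{N\Phi_\rho}\bigl(1+O(N^{-1})\bigr).
\]
\end{lem}
\begin{proof}
Let $Q_j$ be the derivative of $\Theta_j$ with respect to $A^j$. It is block triangular, and
\[
 \det Q_j=\pm\det(\partial_x\partial_y\Psi_j)\prod_i(1+x_i^jy_i^j)^{-2}.
\]
So the square of the amplitude in \eqref{eq:local} is $\pm\det Q$, where $Q:=\bigoplus Q_j$.

Let $D_j$ be the differential of the $j$th step of the flow. Since $\Theta_j$ vanishes on the graph of that step, the Hessian of $\Phi$ equals $QP$, where $(Pp)_j:=p_j-D_jp_{j-1}$.

The function $\Psi_j$ is invariant. Hence, for $C\in\g$, the value of $\Theta_j$ on $\iota C$ is
\[
 \Tr\bigl(C\mu(A^j)\bigr)-\Tr\bigl(C\mu(A^{j-1})\bigr).
\]
Differentiating with respect to $A^j$ at the critical point gives $\iota^*Q=\sum_jd\mu(A^j)$, where $\g^*$ is identified with $\g$ by the trace. Eliminating $p_1,\dots,p_{L-1}$, we obtain
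\[
 \det{}'(QP;\iota^*)=\pm\det Q\cdot\det{}'(1-d\kappa;d\mu)=\pm\delta\det Q.
\]

The Gaussian integral has dimension $2nL-3$, and $\det Q$ cancels against the amplitude. What remains is $(N/2\pi)^{3/2}\operatorname{vol}(\mathrm{SO}(3))\,\delta^{-1/2}$ times the factor \eqref{eq:Q}. For our metric $\SU$ is a sphere of radius $\sqrt2$, so $\operatorname{vol}(\mathrm{SO}(3))=2^{3/2}\pi^2$.
\end{proof}

Now define
\begin{equation}\label{eq:T}
 T_\rho(\xi):=\pm\frac{\xi^3}{\delta}\Bigl(\frac{\sinh(\xi s)}{\xi s}\Bigr)^2.
\end{equation}
Since $[N]=2(N/\xi)\sinh(\xi/2)(1+O(N^{-2}))$, Lemma~\ref{lem:irr} and \eqref{eq:trace} give the term of $\rho$ in \eqref{eq:main}, for a suitable choice of the sign and of the square root.

\begin{lem}
The abelian orbit contributes $(1+O(N^{-1}))/\Delta(K;e^\xi)$ to $J_N$.
\end{lem}
\begin{proof}
Use the transversal $x_1^0=y_1^0=0$, on which the saddle point is $x=y=0$. The real slice is $\mathcal C\cap\{y_1^0=0\}$. We project it to the transversal by the unipotent group $x\mapsto x+\text{constant}$.

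By invariance under the diagonal torus, the quadratic part of $\Phi$ is $-y^{\mathsf T}B(\xi)x$, and the tangent space of the projected slice is $\{x=B'\bar y\}$, for square matrices $B(\xi)$ and $B'$. The Gaussian integral is
\[
 \int_{x=B'\bar y}e^{-Ny^{\mathsf T}Bx}\prod\frac{N\,dx\wedge dy}{2\pi\I}=\frac{\det B'}{\det(BB')}=\frac1{\det B}.
\]
No square root occurs here. One factor $N$ is left over, and the critical value is $\wri\,\xi/4$. So the contribution to $J_N$ is $b(\xi)+O(N^{-1})$, where $b$ is meromorphic on $|\xi|<2\pi$. The function $b$ is determined by the subdivision alone, and does not depend on $\theta$ or $\mathcal C$.

As $\theta'\to0$, the Artin action on $(C_{\I\theta'}\cap\SU)^n\cong(S^2)^n$ converges in $C^1$ to the permutation $\sigma$. Hence for small $\theta'$ its only fixed points are abelian, and $\theta'$ is regular. Take a subdivision that is fine enough for both $\theta$ and $\theta'$. Then $J_N\to b$ near $\I\theta'$. Theorem~\ref{thm:GL} gives $b=1/\Delta(K;e^\xi)$ there, and therefore everywhere.
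\end{proof}

This proves \eqref{eq:main}. Lemma~\ref{lem:cycle} and its proof also show that $\Re(S_\rho/\xi)=0$ at $\xi=\I\theta$.

\section{Topological meaning of $S_\rho$ and $T_\rho$}\label{sec:top}
In this section we prove assertions (1) and (2) of Theorem~\ref{thm:main}.

\subsection{Reidemeister torsion}
Write $\rho_\xi(m)=e^{\xi A'}$ with $A'\in\mathcal O$. The groups $H^1$ and $H^2$ of $E_K$ with coefficients in $\operatorname{Ad}\rho_\xi$ are one-dimensional. Choose the generators that pair to $1$ with $A'\otimes[m]$ and $A'\otimes[\partial E_K]$ under the trace form. The torsion of the cochain complex with these bases is the twisted Reidemeister torsion with respect to $m$. It is defined up to sign. We follow the cohomological convention of \cite{HM,Murakami}, in which an isomorphism $C^1\to C^2$ contributes the inverse of its determinant. The computation below is close to that of Dubois \cite{Dubois}.

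The Artin presentation gives a complex, simple homotopy equivalent to $E_K$, with one vertex, $n$ edges, $n$ faces and one $3$-cell. The $3$-cell records that the braid fixes the product of the generators. The cochain complex is
\[
 \g\xrightarrow{\iota}T(\SL^n)\xrightarrow{1-d\kappa}T(\SL^n)\xrightarrow{\varpi}\g.
\]
Here the tangent spaces are taken at $(M_1,\dots,M_n)$ and are trivialized by translation. The map $\kappa$ now denotes the Artin action, and $\varpi$ is the differential of the product.

Replacing $T(\SL^n)$ by $T(C_\xi^n)$ gives an acyclic subcomplex. Identify the quotient in degrees $1$ and $2$ with $\C^n$ by the functionals $\Tr(A_i'\,dM_i\,M_i^{-1})$. They are the logarithmic differentials of the eigenvalues of the $M_i$, so $d\kappa$ permutes them cyclically.

Consequently $H^1$ of the quotient is generated by $(1,\dots,1)$, which pairs to $1$ with $A'\otimes[m]$. Its $H^2$ is detected by the sum of the coordinates. This sum is the pairing with $A'\otimes[\partial E_K]$, because the boundary torus consists of $n$ annuli and each annulus passes once over one face. With these bases the quotient has torsion $\pm1$. By multiplicativity, the torsion of $E_K$ is $\pm1/\det'(1-d\kappa;\varpi)$, computed on $T(C_\xi^n)$.

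Pull back by $\M_0$. The product of the $M_i$ is $e^{\xi\mu}$. So $\varpi$ is $d\mu$ followed by the differential of $\mu\mapsto e^{\xi\mu}$, whose determinant is $\xi^3(\sinh(\xi s)/\xi s)^2$. Therefore
\[
 \frac1{\det'(1-d\kappa;\varpi)}=\frac{\xi^3}\delta\Bigl(\frac{\sinh(\xi s)}{\xi s}\Bigr)^2=\pm T_\rho(\xi),
\]
which is assertion (1).

\subsection{Chern--Simons invariant}
Let $\varphi,\tau\in\mathbb R/\Z$ be coordinates on $\partial E_K$ along the meridian and the longitude. Choose a flat connection $d+\mathsf A$ with holonomy $\rho_\xi$ such that $\mathsf A=-\frac h2(\xi\,d\varphi+\eta\,d\tau)$ on $\partial E_K$. The invariant of Kirk and Klassen \cite{KK}, in the normalization that we use, is
\[
 \CS_{\xi,\eta}(\rho_\xi):=-\frac12\int_{E_K}\operatorname{cs}(\mathsf A)\in\C/4\pi^2\Z,
\]
where $\operatorname{cs}(\mathsf A):=\Tr(\mathsf A\wedge d\mathsf A+\frac23\mathsf A\wedge\mathsf A\wedge\mathsf A)$. We orient $S^3$ by the coordinates $(\Re\zeta,\Im\zeta,t)$.

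Take the closed solution of \eqref{eq:Sch} that corresponds to $\rho_\xi$, and put $\mathsf H:=\int_0^1H\,dt$. When $v$ is carried once around the knot, it is multiplied by a number $\ell$. Proposition~\ref{prop:short}(2) gives
\begin{equation}\label{eq:action}
 e^{\Phi_\rho}=\ell\,e^{-\mathsf H},\qquad \xi\frac{d\Phi_\rho}{d\xi}=\mathsf H.
\end{equation}
Put $\tilde\eta:=2(\Phi_\rho+\mathsf H)$. Then $\ell=e^{\tilde\eta/2}$, and \eqref{eq:S} gives $\eta=\tilde\eta-\wri\,\xi$.

On $(\C\times S^1)\setminus K$ the form
\[
 \mathsf A_0:=-a\sum_iA_i(t)\,d\log(\zeta-z_i(t))
\]
is flat, by \eqref{eq:Sch}. It and its differential involve only $d\zeta$ and $dt$, so $\operatorname{cs}(\mathsf A_0)=0$. Thus the whole invariant comes from the gauge transformations that put $\mathsf A_0$ in normal form.

Near $K$ use the coordinates $(\zeta_i,\tau)$. Since $a\notin\Z$, there is a gauge transformation $g$, holomorphic in $\zeta_i$, that makes the $d\zeta_i$ component equal to $-ah/2\zeta_i$. By flatness the $d\tau$ component is then diagonal and independent of $\zeta_i$. At $\zeta_i=0$ the $dt$ component of $\mathsf A_0$ is $-\Gamma_i$, whose parallel transport is \eqref{eq:Sch}. So, after a diagonal change depending on $\tau$, we have
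\[
 \mathsf A_0^g:=g^{-1}\mathsf A_0g+g^{-1}dg=-\frac h2\bigl(a\,d\log\zeta_i+\tilde\eta\,d\tau\bigr).
\]
A curve with constant $\zeta_i$ has linking number $\wri$ with $K$. Hence the longitude has eigenvalue $e^{\eta/2}$, and this is the required normal form on the boundary of a tube around $K$.

Near $\zeta=\infty$ take $g=Y(\zeta/R)^{-a\mu}$. It is holomorphic in $\zeta$, equals $1$ at infinity, and gives $\mathsf A_0^g=-a\mu\,d\log\zeta$. Restricted to $|\zeta|=R$, this form extends with $\operatorname{cs}=0$ over the solid torus around the braid axis.

The group $\SL$ is $2$-connected, so these local maps extend to a map $g\colon\C P^1\times S^1\to\SL$. We use the identity
\[
 \operatorname{cs}(\mathsf A_0^g)=\operatorname{cs}(\mathsf A_0)+d\Tr(\mathsf A_0^g\wedge g^{-1}dg)-\tfrac13\Tr(g^{-1}dg)^3.
\]
The last term vanishes wherever $g$ is holomorphic in $\zeta$. Its integral over the remaining part is therefore in $8\pi^2\Z$. By Cauchy's formula the boundary term at $|\zeta|=R$ is zero, and the one around $K$ is
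\[
 \xi\oint\Tr\Bigl(\frac h2\,g^{-1}\partial_\tau g\Bigr)\Big|_{\zeta_i=0}d\tau
 =\xi\Bigl(\sum_i\int_0^1\Tr(A_i\Gamma_i)\,dt-\frac{\tilde\eta}2\Bigr)
 =\xi\Bigl(2\mathsf H-\frac{\tilde\eta}2\Bigr).
\]
Hence $\CS_{\xi,\eta}(\rho_\xi)\equiv\xi\tilde\eta/4-\xi\mathsf H=S_\rho-\xi\eta/4$. This is assertion (2).

\section{Proof of Proposition~\ref{prop:short}}\label{sec:short}
We first show that the kernel has no zeros near $B$. We use a cluster expansion, as is done for the short-time dynamics of spin systems in \cite{WA}.

Put $k_N:=\langle w|U(t',t)|v\rangle/\prod_i(w_iv_i)^{N-1}$. This is a holomorphic function on $X$. Regard $U$ as an operator on $n(N-1)$ copies of $\C^2$, which we call sites. Then $k_N$ is the trace of $U$ against the tensor product of the matrices $A_i+\frac12$, one at each site. These matrices have trace $1$, and their trace norms are bounded by some $\varrho\ge1$ on a fixed large neighborhood of $B$.

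The operator $\Omega_{ij}$ is a sum over pairs of sites. Each pair enters \eqref{eq:KZ} with integrated norm at most $\epsilon:=C(t'-t)/N$. Expand $U$ in iterated integrals, and group the terms by the graph of the pairs that occur. The contribution of a graph is the product of those of its connected components. Hence
\[
 k_N=\sum\omega(I_1)\cdots\omega(I_r),
\]
where the sum is over all families of disjoint sets of at least two sites, and $\omega(I)$ is the total contribution of the connected graphs on $I$.

Each edge contributes at most $e^\epsilon-1$. Choosing a spanning tree first, we get for $|I|=p$
\[
 |\omega(I)|\le\varrho^p\,p^{p-2}(e^\epsilon-1)^{p-1}e^{\epsilon p^2/2}.
\]
At most $(nN)^{p-1}/(p-1)!$ such sets contain a given site, and $p\le nN$. So for small $t'-t$ the sum of $|\omega(I)|e^{|I|}$ over all $I$ containing a given site is at most $C'(t'-t)<1$.

This is the condition of Koteck\'y and Preiss \cite{KP}; see also \cite[Theorem 5.4]{FV}. Their theorem says that $k_N$ then has a logarithm, holomorphic in the $\omega(I)$, of modulus at most $\sum_I|\omega(I)|e^{|I|}$. Thus $\psi_N:=N^{-1}\log k_N$ is holomorphic and $O(t'-t)$, uniformly in $N$. By Cauchy's estimates the same is true of its derivatives.

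An element $C\in\g$ in the $i$th factor acts on $k_N$ as $(N-1)\Tr(CA_i)$ plus a holomorphic vector field on $X$. So \eqref{eq:KZ} takes the form
\[
 \partial_{t'}\psi_N=\mathcal H_0(\psi_N)+N^{-1}\mathcal H_1(\psi_N)+N^{-2}\mathcal H_2(\psi_N).
\]
Here $\mathcal H_0$ is a polynomial in the first derivatives, $\mathcal H_1$ and $\mathcal H_2$ are polynomials in the derivatives of order at most two, and all coefficients are independent of $N$.

The difference $\psi_N-\psi_{N'}$ therefore satisfies a linear first-order equation with bounded holomorphic coefficients, zero initial value, and source $O(1/N+1/N')$. Integrating along characteristics in a slightly smaller domain, we get $\psi_N=\psi+O(N^{-1})$ for some $\psi$. The same argument applied to $N(\psi_N-\psi)$ gives $\psi_N=\psi+N^{-1}\psi^{(1)}+O(N^{-2})$. This is the expansion in (1).

The leading term gives the Hamilton--Jacobi equation $\partial_{t'}\Psi=H$, where $H$ is evaluated at $w_i$ and at the vectors $\partial\Psi/\partial w_i$. Its characteristics are \eqref{eq:Sch}. Along them $\partial\Psi/\partial v_i$ is constant, $\xi\,\partial_\xi\Psi$ has derivative $H$, and $\Psi$ has derivative $H-\sum_iw_i\Gamma_iv_i=-H$. This proves (2).

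To find $\chi$, use affine coordinates. An element of $\g$ acts in the $i$th factor as
\[
 \Bigl(b\,\partial_{y_i}+\frac{b'}2\Bigr)-\frac N2b',
\]
where $b(y_i)$ is a polynomial of degree at most two. The operator $\Omega_{ij}$ is a sum of products of two such operators in different variables. Apply these products to $e^{N\Psi}\chi$ and collect the next-to-leading terms. The result is
\[
 \partial_{t'}\chi=\sum_i\Bigl(V_i\,\partial_{y_i}\chi+\frac12(\partial_{y_i}V_i)\chi\Bigr),
\]
where $V_i(y)$ is the derivative of $H$ with respect to $\partial\Psi/\partial y_i$. Thus $\partial_{t'}\chi^2=\sum_i\partial_{y_i}(V_i\chi^2)$.

The functions $\partial\Psi/\partial x_j$ are annihilated by $\partial_{t'}-\sum V_i\partial_{y_i}$. So their Jacobian $\det(\partial_x\partial_y\Psi)$ satisfies the same equation as $\chi^2$. At $t'=t$ both equal $\prod_i(1+x_iy_i)^{-2}$. This completes (1).

For (3), let $g_i\in\SL$ act by $\varepsilon^{1/2}$ on $v_i$ and by $\varepsilon^{-1/2}$ on its orthogonal complement. Then
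\[
 |w_ig_i^{-1}|\,|g_iv_i|\le|w_iv_i|+\varepsilon|w_i||v_i|.
\]
For $g=(g_1,\dots,g_n)$ we have $\|g\Omega_{ij}g^{-1}\|\le C'_\varepsilon N^2$, and so $\|gUg^{-1}\|\le e^{C_\varepsilon(t'-t)N}$. Now write $U=g^{-1}(gUg^{-1})g$. \qed

\section{Proof of Proposition~\ref{prop:unitary}}\label{sec:unitary}
Here $a=\theta/2\pi$ is real and $0<na<1$. Put $\mathcal U:=(C_\xi\cap\SU)^n\cong(S^2)^n$. The first two steps are a framed version of the theorem of Mehta and Seshadri \cite{MS} for small weights.

\subsection{Existence of the Fuchsian equation}
Let $(M_i)\in\mathcal U$, and write $M_i=e^{\xi A_i'}$ with $A_i'$ Hermitian. Each $M_i$ is at distance $\theta/2$ from $1$ in the unit sphere $\SU$. Since $n\theta/2<\pi$, their product is $e^{\xi\mu}$, where $\mu$ is traceless and Hermitian, depends smoothly on $(M_i)$, and has $0\le s\le n/2$.

Consider the multivalued holomorphic vector functions $f$ with monodromy $f\mapsto M_i^{-1}f$ such that $\zeta_i^{aA_i'}f$ is holomorphic at $z_i$ and $\zeta^{a\mu}f$ is holomorphic at infinity. They are the sections of a vector bundle of rank two and degree zero on $\C P^1$.

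If this bundle were non-trivial, it would have a non-zero section vanishing at infinity. The function $|f|\prod_i|\zeta_i|^{a/2}$ would then be single-valued, subharmonic, bounded near each $z_i$, and $O(|\zeta|^{na-1})$ at infinity. By the maximum principle it would vanish, which is a contradiction.

So the bundle is trivial. The inverse of a suitable matrix of sections has the form $Y_1=(1+O(\zeta^{-1}))\zeta^{a\mu}$. Then $Y:=R^{-a\mu}Y_1$ is the normalized solution of an equation \eqref{eq:Fuchs} with $A\in X_\xi$, and its monodromy is $(M_i)$. Smooth dependence on $(M_i)$ and $t$ follows from the inverse function theorem.

\subsection{The projection to $W$}
We show that $\Lambda_t\to W$ is an immersion for large $R$. It is then a covering of a simply connected manifold, and hence a diffeomorphism.

Suppose that a unit tangent vector of $\mathcal U$ leaves every $[w_i]$ stationary. Denote the derivative along it by a dot, and put $f:=Y^{-1}\dot Y$. Continuation along the $i$th loop acts by
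\begin{equation}\label{eq:cocycle}
 f\mapsto M_i^{-1}fM_i+M_i^{-1}\dot M_i.
\end{equation}
Thus the norm $|f+f^*|$ is single-valued and subharmonic.

Near $z_i$ write $Y=g(\zeta)\zeta_i^{ah/2}k$ with $k\in\SU$. The second column of $g(z_i)$ spans $\ker w_i$. So the upper right entry of $g^{-1}\dot g$ vanishes at $z_i$. As $0<a<1$, it follows that $f$ is bounded near $z_i$.

Put $\epsilon_R:=R^{na-1}\log R$. For $R/4\le|\zeta|\le R$ we have $Y=(1+E)(\zeta/R)^{a\mu}$ with $E=R^{-a\mu}O(\zeta^{-1})R^{a\mu}$. Both $E$ and $\dot E$ are $O(\epsilon_R)$, uniformly on $\mathcal U$ and in $t$. So on the principal branch $f=f_0+O(\epsilon_R)$, where $f_0$ is the corresponding logarithmic derivative of $(\zeta/R)^{a\mu}$. It satisfies
\[
 f_0(R)=0,\qquad \zeta\,\frac{df_0}{d\zeta}=a\,(\zeta/R)^{-a\mu}\,\dot\mu\,(\zeta/R)^{a\mu},
\]
and it is anti-Hermitian on $|\zeta|=R$.

The maximum principle now gives $f+f^*=O(\epsilon_R)$ on the whole disk $|\zeta|\le R$. By the gradient estimate for harmonic functions, $|df/d\zeta|$ is $O(\epsilon_R)$ divided by the distance to the punctures and the boundary circle. At $\zeta=R/2$ this gives $\dot\mu=O(\epsilon_R)$, and then $f(R/2)=O(\epsilon_R)$.

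Finally, integrate $df$ along the standard loops, based at $R/2$. By \eqref{eq:cocycle} we get $\dot M_i=O(\epsilon_R\log R)$ for all $i$. For large $R$ this contradicts the choice of a unit vector.

\subsection{Exactness}
Since $W$ is simply connected, it is enough to show that $\Re d\alpha=0$ on $\Lambda_t$. This reflects the known relation between $d\alpha$ and Goldman's form \cite{Goldman,AM}. We give a direct argument.

The contraction of $d\alpha$ with a vector field $\dot A_i=[C_i,A_i]$ is $\sum_i\Tr(C_i\,dA_i)$. If all $C_i$ equal one element $C\in\mathfrak{su}(2)$, the field is tangent to $\Lambda_t$. Its contraction is $\Tr(C\,d\mu)$, which is purely imaginary on $\Lambda_t$.

Next let $\Sigma$ be a simple closed curve avoiding the punctures. Let $M$ be the monodromy along it and $M^0$ the traceless part of $M$. Put
\[
 C(z):=a\oint_\Sigma\frac{Y(\zeta)M^0Y(\zeta)^{-1}}{\zeta-z}\,d\zeta.
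\]
The variation formula for holonomy gives $d\Tr M=\sum_i\Tr(C(z_i)\,dA_i)$. Integration by parts gives
\[
 \frac{dC}{dz}+[C(z),\mathcal B(z)]=\sum_i\frac{a\,[C(z_i),A_i]}{z-z_i}.
\]
So along the field $\dot A_i=[\I C(z_i),A_i]$ we have $\dot Y=\I CY$ outside $\Sigma$. The function $C$ jumps by $\xi YM^0Y^{-1}$ across $\Sigma$, and therefore $\dot Y=\I CY+\theta YM^0$ inside.

Thus the monodromies outside $\Sigma$ are stationary, and those inside are conjugated infinitesimally by $\theta M^0\in\mathfrak{su}(2)$. So this field is tangent to $\Lambda_t$. Its contraction with $d\alpha$ is $\I\,d\Tr M$, which is again purely imaginary on $\Lambda_t$.

All these fields lie in the kernel of $\Re d\alpha|_{\Lambda_t}$. At a generic point the functions $\Tr(M_iM_j)$ have rank $2n-3$, so their fields span $\ker d\mu$ over $\C$. If also $\mu\ne0$, this space meets the three-dimensional tangent space of the orbit in a line. The kernel therefore has dimension at least $2n-1$. A $2$-form with such a kernel on a space of dimension $2n$ is zero. By continuity $\Re d\alpha$ vanishes on all of $\Lambda_t$. \qed

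\section{Proof of Corollary~\ref{cor}}
Put $\theta=\tau/k$. Identify $\mathcal U$ with $(S^2)^n$ by $M_i=e^{\I\theta A_i'}$. A full twist acts by conjugation with the product of the $M_i$. So, as $k\to\infty$, the Artin action converges in $C^1$ to a map $\kappa_\infty$. This map rotates all the $A_i'$ about $\mu=\sum A_i'$ through the angle $2\tau s$, and then applies $\sigma$.

A non-diagonal fixed point of $\kappa_\infty$ is an orbit of a non-trivial rotation. It has $0<s<n/2$ and $2n\tau s\in2\pi\Z$. Our choice of $\tau$ leaves only $s=\pi/n\tau$. So there is exactly one conjugation orbit of such points, a regular $n$-gon at a fixed latitude.

Consider a fixed tangent vector at this configuration. After subtracting an infinitesimal conjugation, we may assume that it keeps the axis fixed. The closing condition then forces $\dot s=0$. Hence the latitude is stationary, and the vector is a rotation about the axis. At a diagonal point, a fixed vector that keeps the axis fixed is invariant under the rotation through $n^2\tau\notin2\pi\Z$, and so is zero. In both cases the kernel of $1-d\kappa_\infty$ is the tangent space of the orbit.

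The Artin action preserves $\mu=\xi^{-1}\log\prod M_i$, which is a submersion near the $n$-gon. So its fixed points there are given by $2n-3$ equations, and these have full rank in the limit. By the implicit function theorem, for large $k$ there is exactly one irreducible orbit, and the condition of Lemma~\ref{lem:clean} holds. The same is true for nearby values of $\theta$. Hence Theorem~\ref{thm:main} applies, and $\Re(S_\rho/\xi)=0$ on a segment of the imaginary axis.

Realize the full twists by rigid rotations. Then
\[
 \frac{\mathsf H}\xi=k\sum_{i<j}\Tr(A_iA_j)+O(1)=k\Bigl(s^2-\frac n4\Bigr)+O(1).
\]
The contribution of $\beta$ is bounded here, because $\Tr(A_iA_j)$ does not depend on $R$, and for fixed $R$ the map $A\mapsto(A_i')$ tends to the identity as $\theta\to0$. Since $\wri=kn(n-1)+O(1)$, formulas \eqref{eq:S} and \eqref{eq:action} give
\[
 \frac d{d\xi}\Bigl(\frac{S_\rho}\xi\Bigr)=k\Bigl(s^2-\frac{n^2}4\Bigr)+O(1).
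\]
For large $k$ this has negative real part. So $\Re(S_\rho/\xi)>0$ just to the left of the axis, and there the term of $\rho$ dominates \eqref{eq:main}. \qed

\section{Proof of Theorem~\ref{thm:side}}
Suppose that the equality holds almost everywhere. Moving $\theta$ slightly, we may assume $\theta<2\pi$. Put
\[
 f_N(\xi):=J_N(K;e^{\xi/N})\,e^{-NF(\xi)}.
\]
By \eqref{eq:KZ} and \eqref{eq:trace}, the subharmonic functions $N^{-1}\log^+|f_N|$ are uniformly bounded near $\I\theta$. They tend to zero almost everywhere. Dominated convergence and the sub-mean value inequality give $|f_N|\le e^{o(N)}$ uniformly on some disk $|\xi-\I\theta|\le\varrho$.

Let $k>N$ be an integer. At $q=e^{2\pi\I/k}$ the category of $\SU$ at level $k-2$ is unitary \cite[Chapter XII]{Turaev}. So the quantum trace of a braid with $n$ strands has modulus at most $[N]^n$, and $|J_N(K;q)|\le N^{n-1}$. Therefore $|f_N|\le e^{-cN}$ at the points $2\pi\I N/k$ near $\I\theta$, for some $c>0$ and all large $N$.

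Consecutive points of this kind are between $c_1/N$ and $c_2/N$ apart, for positive constants $c_1$ and $c_2$. Let $p$ be the number of them in the disk $|\xi-\I\theta|\le r$. Then $p\ge rN/c_2$ for large $N$. On this disk the sum of the moduli of the Lagrange polynomials for these points is at most
\[
 \sum_{j=0}^{p-1}\frac{(2rN/c_1)^{p-1}}{j!\,(p-1-j)!}\le e^{4rN/c_1}.
\]
Hermite's formula for the interpolation error now gives, on the same disk,
\[
 |f_N|\le e^{-cN+4rN/c_1}+e^{o(N)}\Bigl(\frac{2r}{\varrho-r}\Bigr)^{p}.
\]
For small fixed $r$ both terms decay exponentially. This contradicts the assumed equality. \qed

\end{document}
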